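\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\maA}{\mathcal A}
\newcommand{\maB}{\mathcal B}
\newcommand{\Kond}[2]{{\mathcal K}^{#1}_{#2}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Regularity for subanalytic domains]{Commuting vector fields and
regularity for subanalytic and polyhedral domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ammann, Ionescu, and Nistor proved that strongly elliptic systems lose no
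regularity in weighted Sobolev spaces on polyhedral domains in $\RR^3$.
We extend their theorem to all bounded subanalytic open sets
$\Omega\subset\RR^n$, with no restriction on the singularities. Our main
result is an anisotropic, analytic regularity theorem in the same
generality, which also allows mixed boundary conditions and piecewise
analytic coefficients. For the proof, we show that every bounded
subanalytic set is a finite union of orbits of an action of $\RR^n$ by
bi-Lipschitz maps that depend holomorphically on the group parameter. For
polyhedral domains of any dimension we obtain explicit anisotropic
estimates and characterize the weights for which they hold. As an
application, we construct exponentially convergent conforming
approximations for the Dirichlet problem on every bounded subanalytic domain.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper is about second order elliptic systems on bounded open sets
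$\Omega\subset\RR^n$, $n\ge2$, with piecewise analytic boundary. The model
is the Dirichlet problem
\begin{equation}\label{eq.BVP}
  Pu=f \ \text{ in }\Omega,\qquad u=0\ \text{ on }\pa\Omega,
\end{equation}
with $P$ strongly elliptic on $\overline\Omega$. When $\pa\Omega$ is
singular, $u$ need not have two more Sobolev derivatives than $f$. The usual
remedy is to choose a closed set $\Sigma\subset\pa\Omega$ containing the
singular points, to put $\vartheta:=\dist(\cdot,\Sigma)$, and to work in the
spaces
\begin{equation*}
  \Kond{m}{a}(\Omega):=\{u,\ \vartheta^{|\alpha|-a}\pa^\alpha u\in
  L^2(\Omega),\ |\alpha|\le m\}.
\end{equation*}
Ammann, Ionescu, and Nistor \cite[Theorem 0.1]{AIN} proved that, if $\Omega$
is a polyhedral domain in $\RR^3$ and $\Sigma$ is the union of its edges,
then a solution $u\in\Kond{1}{a+1}$ satisfies
\begin{equation}\label{eq.AIN}
  \|u\|_{\Kond{m+1}{a+1}}\le C\big(\|Pu\|_{\Kond{m-1}{a-1}}
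  +\|u\|_{\Kond{0}{a+1}}\big).
\end{equation}

Two kinds of stronger results are known. The first enlarges the class of
domains. Estimate \eqref{eq.AIN} holds on curvilinear polyhedral domains of
any dimension \cite{BMNZ}, and it has an analogue on domains that acquire
bounded geometry after a conformal change of metric \cite{AGN}. On
subanalytic domains, Valette \cite{V4} proved a $W^{1,p}$ estimate for some
$p>2$, under a condition on the tangent cones.

The second kind improves the conclusion. In \eqref{eq.AIN}, a derivative
along an edge costs a factor $\vartheta$, just as a transverse one does, and
the growth of $C$ with $m$ is not controlled. Exponential convergence of
numerical methods requires \emph{anisotropic} weights and \emph{analytic}
bounds. Analytic bounds on curvilinear polygons are due to Babu\v ska and Guo
\cite{BG}. For anisotropic estimates of finite order in dimension three, see
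\cite{BMN, BCD}. The result closest to ours is that of Costabel, Dauge, and
Nicaise \cite{CDN}. They proved anisotropic analytic regularity on straight
polyhedra in $\RR^3$, for systems with constant coefficients and a wide class
of boundary conditions and weights. See \cite{FMMS} for the fractional
Laplacian on such polyhedra.

We obtain both improvements at once, on every bounded subanalytic open set in
every dimension. This class contains all bounded open sets defined by finitely
many inequalities between functions analytic near their closure. Cusps, horns,
cracks, and edges whose angle varies or closes up are all allowed. As in
\cite{AIN}, regularity is measured by a Lie algebra of vector fields. Ours is
abelian, and its elements are only Lipschitz.

We now describe the contents of the paper. Section \ref{sec.SA} recalls two
theorems of subanalytic geometry. In Section \ref{sec.M} we study holomorphic
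families of Lipschitz maps, and in Section \ref{sec.VF} we use them to
construct the vector fields. These two sections are the core of the paper.
Section \ref{sec.R} contains the proofs of the next two theorems.

\begin{theorem}\label{thm.iso}
Let $\Omega\subset\RR^n$ be bounded, open, and subanalytic. There is a
non-empty compact subanalytic set $\Sigma\subset\pa\Omega$ of dimension at most
$n-2$ with the following property. Let $P$ be a second order system with smooth
coefficients near $\overline\Omega$, strongly elliptic on $\overline\Omega$.
Let $a\in\RR$ and $m\ge1$. If $u\in\Kond{1}{a+1}(\Omega)$, $u=0$ on
$\pa\Omega$, and $Pu\in\Kond{m-1}{a-1}(\Omega)$, then
$u\in\Kond{m+1}{a+1}(\Omega)$ and \eqref{eq.AIN} holds with $C$ independent
of $u$. For a polyhedral domain, one can take for $\Sigma$ the union of the
faces of dimension at most $n-2$.
\end{theorem}

Here ``$u=0$ on $\pa\Omega$'' means that $\zeta u\in H^1_0(\Omega)$ for all
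$\zeta\in C_c^\infty(\RR^n\smallsetminus\Sigma)$.

For the main theorem, let $\Gamma\subset\pa\Omega$ be closed and subanalytic,
and let $V$ be the closure in $H^1(\Omega;\CC^d)$ of the functions that vanish
near $\Gamma$. Thus $\Gamma=\pa\Omega$ gives the Dirichlet problem and
$\Gamma=\emptyset$ the Neumann problem. Let $A$ be a bounded matrix function,
and assume that the form
$\maB(u,v):=\int_\Omega A\,(u,\nabla u)\cdot\overline{(v,\nabla v)}\,dx$
satisfies
\begin{equation}\label{eq.Garding}
  \operatorname{Re}\maB(v,v)\ge c\|v\|_{H^1}^2-C\|v\|_{L^2}^2,\qquad v\in V.
\end{equation}
By G\aa rding's inequality, this covers Problem \eqref{eq.BVP}.

\begin{theorem}\label{thm.main}
Let $\Omega\subset\RR^n$ be bounded, open, and subanalytic, and let the entries
of $A$ be bounded and globally subanalytic. There exist Lipschitz vector fields
$X_1,\dots,X_n$ on $\RR^n$, with commuting flows, and constants $C,\ep_0>0$
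with the following properties.
\begin{enumerate}[\rm (i)]
\item $\Omega$ is a finite union of orbits, and the open orbits have full
measure. Each open orbit has analytic coordinates $\tau$, ranging over $\RR^n$,
such that $X_i=\pa/\pa\tau_i$ and the functions $e^{\tau_i}$ are globally
subanalytic.
\item Let $u\in V$ satisfy $\maB(u,v)=\int_\Omega f\cdot\overline v\,dx$ for all
$v\in V$, and let $m\ge1$. If $X^\alpha f\in L^2(\Omega)$ for $|\alpha|\le m-1$,
then $X^\alpha u\in V$ for $|\alpha|\le m$ and, for $0<\ep\le\ep_0$,
\begin{equation}\label{eq.main}
  \sum_{|\alpha|\le m}\frac{\ep^{|\alpha|}}{\alpha!}\|X^\alpha u\|_{H^1}
  \le C\Big(\sum_{|\alpha|\le m-1}\frac{\ep^{|\alpha|}}{\alpha!}
  \|X^\alpha f\|_{L^2}+\|u\|_{L^2}\Big).
\end{equation}
\item If, moreover, $f$ is analytic near $\overline\Omega$, then
$\|X^\alpha u\|_{H^1}\le K^{|\alpha|+1}\alpha!$ for some $K$ and all $\alpha$.
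\end{enumerate}
If $A$ is analytic near $\overline\Omega$, the $X_i$ can be chosen to depend
only on $\Omega$ and $\Gamma$. With these vector fields, {\rm (ii)} also holds
for $A$ merely smooth near $\overline\Omega$, but then $C$ and $\ep_0$ depend
on $m$.
\end{theorem}

The derivatives $X^\alpha$ are taken in the sense of distributions on each open
orbit. The last condition in (i) says that the vector fields are large: a point
at distance $t$ from the boundary of its orbit has $|\tau|=O(\log(1/t))$. This
is the form that anisotropy takes on a general domain. The $X_i$ are not
canonical, and they degenerate along the boundaries of all orbits, including
those inside $\Omega$.

On a polyhedral domain $\PP\subset\RR^n$ there is a canonical statement without
such degeneration, which we prove in Section \ref{sec.PD}. For a face $F$, let
$T_F$ be the linear space parallel to $F$ and $d_F$ the distance to $F$. We
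replace the metric $\vartheta^{-2}g_E$ of \cite{AIN}, with $g_E$ Euclidean, by
\begin{equation*}
  |v|_g^2:=\sum_{\dim F\le n-2}\frac{\dist(v,T_F)^2}{d_F(x)^2},
  \qquad v\in T_x\PP.
\end{equation*}
Let $|D^kw|_g$ be the norm, with respect to $g$, of the ordinary $k$th
derivative of $w$, regarded as a multilinear map. We put
\begin{equation*}
  \|w\|_{m,a,\ep}:=\sum_{k\le m}\frac{\ep^k}{k!}
  \big\|\vartheta^{-a}|D^kw|_g\big\|_{L^2(\PP)}.
\end{equation*}
For $n=3$ these are the anisotropic weights of \cite{CDN}, with all exponents
equal. Let $\vartheta_0$ be the distance to the vertices, and let
$V_a:=\{u\in\Kond{2}{a+1}(\PP),\ u=0\text{ on }\pa\PP\}$.

\begin{theorem}\label{thm.poly}
Let $\PP\subset\RR^n$ be a polyhedral domain, and let $P$ be a second order
system with analytic coefficients near $\overline\PP$, strongly elliptic on
$\overline\PP$. For $a\in\RR$, the following are equivalent.
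\begin{enumerate}[\rm (i)]
\item There is $C$ such that $\|u\|_{\Kond{2}{a+1}}\le
C\big(\|Pu\|_{\Kond{0}{a-1}}+\|\vartheta_0^{-1}u\|_{\Kond{0}{a}}\big)$ for all
$u\in V_a$.
\item There are $c,C,\ep_0>0$ such that, for all $u\in V_a$, $m\ge0$, and
$0<\ep\le\ep_0$,
\begin{equation}\label{eq.poly}
  \sum_{j=0}^2\|\nabla^ju\|_{m,\,a+1-j,\,c\ep}\le
  C\big(\|Pu\|_{m,\,a-1,\,\ep}+\|\vartheta_0^{-1}u\|_{\Kond{0}{a}}\big).
\end{equation}
\end{enumerate}
There is $\eta>0$ such that both statements hold for $|a|<\eta$.
\end{theorem}

In particular, the left side of \eqref{eq.poly} is finite whenever the right
side is. Some restriction on $a$ is necessary (Remark \ref{rem.sharp}).

Finally, in Section \ref{sec.AP} we approximate the solution of \eqref{eq.BVP}
with analytic data, on any bounded subanalytic domain, from explicit
$N$-dimensional subspaces of $H^1_0(\Omega)$. The error is
$O(\exp(-bN^{1/(2n)}))$. We do not claim that this exponent is optimal: on
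polygons and on axiparallel polyhedra in $\RR^3$ the exponent $1/(2n-1)$ is
known, see \cite{SS} and its references.

Several of the ideas that we use have earlier sources. Lipschitz vector fields
tangent to singular sets come from the work of Mostowski \cite{Mos} and
Parusi\'nski \cite{Par}. Lifting maps by interpolation between Lipschitz graphs
is Valette's method \cite{V1}. Deducing analyticity from a family of changes of
variables is the ``parameter trick'' of Masuda and Angenent, see
\cite{Ang, EPS}. The new geometric ingredients are Theorems \ref{thm.stable}
and \ref{thm.action}.

\section{Subanalytic sets}\label{sec.SA}

It helps to keep the following example in mind.

\begin{example}
On the cusp $\{0<x<1,\ 0<y<x^2\}$, take $e^{\tau_1}=x/(1-x)$ and
$e^{\tau_2}=y/(x^2-y)$. The coordinate vector fields are
$X_1=(1-x)(x\pa_x+2y\pa_y)$ and $X_2=y(1-y/x^2)\pa_y$. Both are Lipschitz. Near
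the tip, $X_1$ has length about $x$, although the width of the domain is only
$x^2$.
\end{example}

From now on, \emph{definable} means globally subanalytic. Bounded subanalytic
sets are definable, and so are the restrictions to them of functions analytic
near their closure. We use freely the decomposition into analytic cells and the
basic properties of dimension \cite{vdD, V3}. We also use two standard facts
from the same sources.
\begin{itemize}
\item (Good directions.) If $Z$ is definable and nowhere dense, then, for almost
every direction, all lines with that direction meet $Z$ in finite sets.
\item (\L ojasiewicz inequality.) Let $q_1,q_2$ be definable functions on the
same set, with $q_1$ bounded. If $q_1\to0$ along every sequence along which
$q_2\to0$, then $|q_1|^\nu\le C|q_2|$ for some $\nu\ge1$ and $C$.
\end{itemize}

\subsection{The preparation theorem}
We write $x=(y,z)\in\RR^{n-1}\times\RR$.

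\begin{theorem}[Parusi\'nski \cite{Par}, Lion--Rolin \cite{LR}]\label{thm.prep}
Let $q:\RR^n\to\RR$ be definable. There is a finite partition of $\RR^n$ into
definable cells such that, on each open cell,
\begin{equation*}
  q(y,z)=a_0(y)\,|z-\theta(y)|^{r_0}\,
  U\big(a_1(y)|z-\theta(y)|^{r_1},\dots,a_l(y)|z-\theta(y)|^{r_l}\big).
\end{equation*}
Here $\theta$ and the $a_j$ are definable, $z\ne\theta(y)$ on the cell, and the
$r_j$ are rational. The argument of $U$ stays in a compact set near which $U$ is
analytic and has no zeros.
\end{theorem}

\subsection{Regular systems of hypersurfaces}
For a unit vector $\lambda$, a \emph{Lipschitz graph for $\lambda$} is a set
$\{w+\xi(w)\lambda,\ w\in\lambda^\perp\}$ with $\xi$ definable and Lipschitz.

\begin{theorem}[Valette {\cite[Proposition 3.10]{V1}}, {\cite[Section 5]{V2}}]
\label{thm.Val}
Let $Z\subset\RR^n$ be definable and nowhere dense. There are unit vectors
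$\lambda_1,\dots,\lambda_b$ and sets $H_1,\dots,H_b$ covering $Z$ such that $H_k$
is a Lipschitz graph for $\lambda_k$ and, for $k<b$,
\begin{enumerate}[\rm (i)]
\item $H_{k+1}$ is also a Lipschitz graph for $\lambda_k$, and it lies on or
above $H_k$;
\item the closed region below $H_{k+1}$ is the same for $\lambda_k$ and for
$\lambda_{k+1}$.
\end{enumerate}
\end{theorem}

Following \cite{V1}, we parametrize these hypersurfaces simultaneously. Let
$G_1:\RR^{n-1}\to H_1$ be the graph parametrization, and define $h_k\ge0$ and
$G_{k+1}$ by
\begin{equation*}
  G_{k+1}(y)=G_k(y)+h_k(y)\lambda_k\in H_{k+1}.
\end{equation*}
Each $G_k$ is a definable bi-Lipschitz map onto $H_k$, and each $h_k$ is
definable and Lipschitz. The map $(y,z)\mapsto G_k(y)+z\lambda_k$ is a
bi-Lipschitz homeomorphism of $\RR^n$.

The regions below the $H_k$ increase with $k$. Hence the complement of
$\bigcup H_k$ is the disjoint union of the segments and half-lines
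\begin{gather*}
  I_k(y):=\{G_k(y)+z\lambda_k,\ 0<z<h_k(y)\},\qquad 1\le k<b,\\
  I_0(y):=\{G_1(y)-z\lambda_1,\ z>0\},\qquad
  I_b(y):=\{G_b(y)+z\lambda_b,\ z>0\}.
\end{gather*}
For the same reason, a point of $H_k\cap H_l$ lies on every intermediate $H_j$.
Therefore, for $k<l$,
\begin{equation}\label{eq.overlap}
  G_k(y)=G_l(y')\iff y=y'\ \text{ and }\ h_k(y)=\dots=h_{l-1}(y)=0.
\end{equation}
Theorem \ref{thm.Val} also shows that, if $Z$ is bounded, then
\begin{equation}\label{eq.tube}
  \operatorname{vol}\{x,\ \dist(x,Z)<t\}\le Ct,\qquad 0<t\le1.
\end{equation}

\section{Motions}\label{sec.M}

For $s\in\CC^k$ we write $|s|:=\max|s_i|$. The number $k$ of parameters is
arbitrary.

\begin{definition}
A \emph{motion} of $\RR^n$ is a family of maps $\Psi_s:\RR^n\to\CC^n$, $|s|<1$,
such that $\Psi_0=\id$, each $s\mapsto\Psi_s(x)$ is holomorphic and real for real
$s$, and each $\Psi_s-\id$ is $\frac12$-Lipschitz. The motion \emph{preserves} a
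set $E$ if $\Psi_s(E)=E$ for real $s$.
\end{definition}

For real $s$, the map $\Psi_s$ is a bi-Lipschitz homeomorphism of $\RR^n$. If the
$\Psi_s$ are only defined and uniformly Lipschitz for $s$ near $0$, then
$\Psi_{cs}$ is a motion for small $c>0$, by the Schwarz lemma. Cauchy's estimates
bound the Lipschitz constants of the Taylor coefficients of $\Psi_s$, so
$s\mapsto D\Psi_s$ is holomorphic with values in $L^\infty$.

\begin{lemma}\label{lem.grad}
Let $\Psi$ be a motion preserving the open set $W$, and let $q$ be locally
Lipschitz on $W$. Assume that, for almost every $x\in W$, the functions
$q(\Psi_sx)$ and $(\nabla q)(\Psi_sx)$ extend holomorphically from real $s$ to
$|s|<r$. Assume that the first extension, $q_s(x)$, is bounded locally uniformly
on $W$, and that the second is bounded by $C|\nabla q(x)|$. Then $q_s(x)$ exists
for all $x\in W$, is locally Lipschitz in $x$, and satisfies
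$|\nabla q_s|\le C'|\nabla q|$ almost everywhere, with $C'=C'(C,n)$.
\end{lemma}

\begin{proof}
A bounded sequence of holomorphic functions that converges at real points
converges everywhere (Vitali). This gives the existence of $q_s(x)$ for all $x$
and its continuity in $x$. For real $s$ we have
$\nabla q_s=(D\Psi_s)^T(\nabla q)\circ\Psi_s$. After pairing with a test
function, both sides are holomorphic in $s$. The identity therefore holds in
the sense of distributions for complex $s$, and the bound follows.
\end{proof}

\begin{definition}
A definable function $q$ is \emph{stable on} the definable set $E\subset\RR^n$ if
there are a finite family $\maA\ni E$ of definable sets, a closed, nowhere dense
definable set $Z$, and constants $r,C>0$ with the following property. For every
motion $\Psi$ preserving the sets in $\maA$ and every $x\in E\smallsetminus Z$,
the function $s\mapsto q(\Psi_sx)$ has a holomorphic extension $q_s(x)$ to
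$|s|<r$, and
\begin{equation*}
  |q_s(x)|\le C|q(x)|.
\end{equation*}
\end{definition}

This notion does not refer to any coordinate system. That is what will allow us
to combine the preparation theorem, which singles out one direction, with
Theorem \ref{thm.Val}, which uses many.

\begin{theorem}\label{thm.stable}
Every definable function $q:\RR^n\to\RR$ is stable on $\RR^n$.
\end{theorem}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Functions defined on
subsets are extended by zero. Note that $q$ is stable as soon as it is stable on
each of finitely many sets that cover $\RR^n$ up to a nowhere dense set.

\emph{Step 1: functions of $n-1$ variables.} Let $\pi$ be the projection that
omits the coordinate $x_i$, and let $q=a\circ\pi$. Let $\maA'$ and $Z'$ be given
for $a$ by the induction hypothesis. Assume that $\Psi$ preserves $\pi^{-1}(E')$
for each $E'\in\maA'$. For every fixed value of $x_i$, the maps
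$\pi x\mapsto\pi\Psi_s(x)$ form a motion of $\RR^{n-1}$. It maps each $E'$ into
itself, and likewise its complement, so it preserves $E'$. Hence $q$ is stable.
We shall need the fact that its exceptional set is the \emph{cylinder}
$\pi^{-1}(Z')$.

\emph{Step 2: the function $F(y,z)=z-\theta(y)$.} The gradient of $\theta$ may be
unbounded, so we cannot simply compare $x$ with the point $(y,\theta(y))$. Apply
Step 1 to $\theta$ and to its partial derivatives. We get an open, dense,
definable set $W=W'\times\RR$ on which $F$ is analytic and on which Lemma
\ref{lem.grad} applies, with uniform constants, to all motions that preserve a
suitable finite family containing $W$. Since $\nabla F$ is continuous on $W$,
every segment $[x,x']\subset W$ satisfies
\begin{equation}\label{eq.segment}
  |F_s(x)-F_s(x')|\le C\int_{[x,x']}|\nabla F|,\qquad |s|<r.
\end{equation}

Partition $W$ according to the sign of $F$, the first index $i$ for which
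$|\pa_iF|$ is maximal, and the sign of $\pa_iF$. Decompose each piece into cells,
taking $x_i$ as the last coordinate. It suffices to prove stability on an open
cell
\begin{equation*}
  E=\{x,\ \pi x\in E',\ \zeta_-(\pi x)<x_i<\zeta_+(\pi x)\},
\end{equation*}
where $\pi$ omits $x_i$. On $E$, both $F$ and $\pa_iF$ have constant non-zero
sign, $|\pa_iF|\ge|\pa_zF|=1$, and $|\nabla F|\le\sqrt n\,|\pa_iF|$. Thus $|F|$ is
monotone on the fibers of $\pi$, and the end $\zeta\in\{\zeta_-,\zeta_+\}$ towards
which it decreases is finite. Let $a(\pi x)$ be the limit of $F$ at that end.
Then $a$ is definable and $|a(\pi x)|\le|F(x)|$. After subdividing $E'$ and
discarding a nowhere dense part, we may assume that $a$ is continuous. Let $E_0$
be the graph of $\zeta$ over $E'$. By Dini's theorem, $F|_E$ extends continuously
to $E\cup E_0$, with values $a\circ\pi$ on $E_0$.

Now require that $\Psi$ also preserve $E$, $E_0$, and the sets given by Step 1
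for $a\circ\pi$. Take $x\in E$ outside the exceptional cylinder of $a\circ\pi$.
The point $x^0\in E_0$ with $\pi x^0=\pi x$ is outside that cylinder too. For
$x',x''\in E$ in this fiber, \eqref{eq.segment} gives
\begin{equation*}
  |F_s(x')-F_s(x'')|\le C\sqrt n\,|F(x')-F(x'')|.
\end{equation*}
As $x'\to x^0$ in the fiber, $F_s(x')$ therefore converges uniformly to a
holomorphic function $\ell(s)$, and $|F_s(x)-\ell(s)|\le C\sqrt n\,|F(x)|$. For
real $s$, the points $\Psi_sx'\in E$ tend to $\Psi_sx^0\in E_0$, and hence
$\ell(s)=a(\pi\Psi_sx^0)$. By Step 1 and the identity theorem,
$|\ell(s)|\le C|a(\pi x)|\le C|F(x)|$ on a polydisc of fixed radius. So $F$ is
stable.

\emph{Step 3: the general case.} For a stable function, the Schwarz lemma gives
$|q_s(x)-q(x)|\le(C+1)r^{-1}|s|\,|q(x)|$. It follows, after decreasing $r$, that
the following functions are stable on a given set: products of stable functions;
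real powers of the modulus of a stable function without zeros; and
$U(q_1,\dots,q_l)$, if the $q_j$ are stable and $(q_1,\dots,q_l)$ stays in a
compact set near which $U$ is analytic without zeros. Theorem \ref{thm.prep} and
the first two steps complete the proof.
\end{proof}

The simplest motions give Cauchy estimates. Bounds of this kind are familiar
from the theory of analytic parametrizations, see \cite{BN}.

\begin{corollary}\label{cor.Cauchy}
For every definable $q:\RR^n\to\RR$, $n\ge1$, there is a non-empty, closed,
nowhere dense definable set $Z$ outside of which $q$ is analytic and
$|\pa^\alpha q|\le C_\alpha\dist(\cdot,Z)^{-|\alpha|}|q|$.
\end{corollary}

\begin{proof}
Add to the exceptional set of $q$ one point and the boundaries of the sets in
$\maA$. If $d=\dist(x,Z)>0$, then
$\Psi_s(x')=x'+(d-|x'-x|)_+\,s/(2\sqrt n)$, $s\in\CC^n$, is a motion. It is the
identity outside $B(x,d)$, so it preserves $\maA$. Apply Cauchy's estimates to
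$q_s(x)$.
\end{proof}

\section{Commuting vector fields}\label{sec.VF}

\begin{theorem}\label{thm.action}
Let $\maA$ be a finite family of definable subsets of $\RR^n$. There is an action
$\Phi$ of the group $\RR^n$ on $\RR^n$ such that:
\begin{enumerate}[\rm (i)]
\item for some $c>0$, the family $\Phi_{cs}$ extends to a motion;
\item there are finitely many orbits, and each set in $\maA$ is a union of orbits;
\item $\Phi_s(x)$ is a definable function of $(e^{s_1},\dots,e^{s_n},x)$;
\item every orbit $O$ of dimension $n$ is open, and for $x\in O$ the map
$\tau\mapsto\Phi_\tau(x)$ is an analytic diffeomorphism $\RR^n\to O$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $n$, starting from $n=0$. Apply Theorem \ref{thm.Val} to the
union of the boundaries of the sets in $\maA$. Each $I_k(y)$ is then contained in,
or disjoint from, each $E\in\maA$. Let $\maA'$ consist of the following subsets of
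$\RR^{n-1}$:
\begin{itemize}
\item the sets $\{h_k=0\}$, $G_k^{-1}(E)$, and $\{y,\ I_k(y)\subset E\}$, for all
$k$ and all $E\in\maA$;
\item the sets given by Theorem \ref{thm.stable} for the $h_k$, for the components
of the $G_k$, and for the first partial derivatives of all these functions.
\end{itemize}
Let $\Phi'$ be the action associated to $\maA'$. For $s=(s',s_n)$, put
$y_s:=\Phi'_{s'}(y)$ and
\begin{equation*}
  \sigma_s(t):=\frac{e^{s_n}t}{1-t+e^{s_n}t},\qquad 0\le t\le1.
\end{equation*}
We define, for $0\le t\le1$, $z\ge0$, and $1\le k<b$,
\begin{equation}\label{eq.action}
\begin{split}
  \Phi_s\big(G_k(y)+t\,h_k(y)\lambda_k\big)
     &:=G_k(y_s)+\sigma_s(t)\,h_k(y_s)\lambda_k,\\
  \Phi_s\big(G_1(y)-z\lambda_1\big)&:=G_1(y_s)-e^{s_n}z\lambda_1,\\
  \Phi_s\big(G_b(y)+z\lambda_b\big)&:=G_b(y_s)+e^{s_n}z\lambda_b.
\end{split}
\end{equation}
These formulas are given on finitely many closed definable sets that cover
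$\RR^n$. They agree on overlaps, by \eqref{eq.overlap} and the invariance of
$\{h_k=0\}$. They define an action that satisfies (iii) and preserves $\maA$. Its
orbits are the sets $G_k(O')$ and the non-empty sets $\bigcup_{y\in O'}I_k(y)$,
where $O'$ is an orbit of $\Phi'$. This proves (ii). An orbit has dimension $n$
only if it is of the second kind with $O'$ open. In that case it is open and the
action on it is free.

We now prove (i). By the choice of $\maA'$ and Lemma \ref{lem.grad}, the functions
$G_k(y_s)$ and $h_k(y_s)$ extend holomorphically to a fixed polydisc, for all $y$.
The extensions, denoted by the same symbols, are uniformly Lipschitz in $y$.
Moreover,
\begin{equation}\label{eq.thick}
  |h_k(y_s)|\le Ch_k(y)
\end{equation}
for $y$ in a dense set, and hence for all $y$. Thus \eqref{eq.action} makes sense
for small complex $s$. The formulas still agree on overlaps, by the identity
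theorem.

The last two formulas are uniformly Lipschitz in $(y,z)$. For the first, take two
points with $z=th_k(y)$ and $z'=t'h_k(y')$. Then
\begin{equation*}
  h_k(y)\,|t-t'|\le|z-z'|+|h_k(y)-h_k(y')|.
\end{equation*}
Since $\sigma_s$ and its derivative in $t$ are uniformly bounded,
\eqref{eq.thick} yields
\begin{align*}
  |\sigma_s(t)h_k(y_s)-\sigma_s(t')h_k(y'_s)|
  &\le C|t-t'|\,h_k(y)+C|h_k(y_s)-h_k(y'_s)|\\
  &\le C\big(|z-z'|+|y-y'|\big).
\end{align*}
The coordinates $(y,z)$ are bi-Lipschitz, so $\Phi_s$ is uniformly Lipschitz on
each of our closed sets. These cut any segment into finitely many intervals.
Hence $\Phi_s$ is uniformly Lipschitz on $\RR^n$, and (i) follows.

Finally, let $O$ be an open orbit and $\phi(\tau)=\Phi_\tau(x)$, $x\in O$. The
identity $\phi(\tau+s)=\Phi_s(\phi(\tau))$ and (i) show that the bijection $\phi$
is analytic. By Sard's theorem, $D\phi$ is invertible at some point. The same
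identity shows that it is invertible everywhere, because each $\Phi_s$ is
bi-Lipschitz.
\end{proof}

We put $X_i:=\pa_{s_i}\Phi_s|_{s=0}$. These vector fields are Lipschitz, and on an
open orbit they are the coordinate vector fields of $\tau=\phi^{-1}$. The Jacobian
$J=|\det D\phi|$ satisfies
\begin{equation}\label{eq.Jac}
  C^{-1}J(\tau)\le J(\tau+s)\le CJ(\tau),\qquad |s|\le1.
\end{equation}
If $\Omega$ is invariant, then $L^2(\Omega)$ is a finite direct sum of spaces
$L^2(\RR^n,J\,d\tau)$, on which $\Phi$ acts by translations. We obtain:

\begin{lemma}\label{lem.transl}
Let $w\in L^2(\Omega)$. The map $s\mapsto w\circ\Phi_s$ is $C^m$ with values in
$L^2(\Omega)$ if, and only if, $X^\alpha w\in L^2(\Omega)$ for $|\alpha|\le m$.
Its derivatives are then $(X^\alpha w)\circ\Phi_s=X^\alpha(w\circ\Phi_s)$.
\end{lemma}

\section{Regularity results}\label{sec.R}

\subsection{Isotropic estimates}

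\begin{proof}[Proof of Theorem \ref{thm.iso}]
Choose orthonormal coordinates such that each projection $\pi_i$ along a
coordinate axis has finite fibers on $\pa\Omega$. For each $i$, take a cell
decomposition compatible with $\pa\Omega$, with $x_i$ as the last coordinate. Over
an open cell of $\RR^{n-1}$, the set $\pa\Omega$ consists of the graphs of
analytic functions $\xi_1<\dots<\xi_l$, and $\Omega$ consists of some of the bands
between consecutive graphs. Let $Z_i$ be the union of the non-open cells, the
boundaries of the sets $\{|\nabla\xi_k|<n\}$, and the sets given by Corollary
\ref{cor.Cauchy} for all the functions $\pa_j\xi_k$ and $\xi_j-\xi_k$. Put
\begin{equation*}
  \Sigma:=\pa\Omega\cap\bigcup_i\pi_i^{-1}(Z_i).
\end{equation*}
This set is compact and has dimension at most $n-2$. It contains the limit points
of the graphs above the boundaries of their cells, so it is not empty.

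Let $x\in\pa\Omega\smallsetminus\Sigma$, and rescale so that $\vartheta(x)=1$. The
rescaled operators, multiplied by $\vartheta(x)^2$, are uniformly strongly
elliptic, and their coefficients are bounded with all derivatives. We claim that
\begin{equation}\label{eq.local}
  \|u\|_{H^{m+1}(\Omega\cap B(x,c))}\le
  C\big(\|Pu\|_{H^{m-1}(\Omega\cap B(x,1/2))}
  +\|u\|_{L^2(\Omega\cap B(x,1/2))}\big),
\end{equation}
with $c$ and $C$ independent of $x$.

Near $x$, the boundary is an analytic hypersurface. Choose $i$ such that the $i$th
component of its normal at $x$ is the largest in modulus. Then $x=(y,\xi_k(y))$
with $y=\pi_ix\notin Z_i$ and $|\nabla\xi_k(y)|<n$. On the ball of radius
$d=\dist(y,Z_i)$ around $y$ we still have $|\nabla\xi_k|<n$. The graph over this
ball has a limit point in $\Sigma$, so $(n+1)d\ge1$. Hence, on $B(y,c_0)$ with
$c_0=1/(2n+2)$,
\begin{equation*}
  |\pa^\alpha\nabla\xi_k|\le C_\alpha,\qquad
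  |\pa^\alpha(\xi_j-\xi_{j'})|\le C_\alpha|\xi_j-\xi_{j'}|\quad
  \text{for all }j,j'.
\end{equation*}
In particular, each difference is comparable on this ball to its value at $y$.

Consider a band of $\Omega$ that meets $B(x,c)$, $c<c_0$. Let $h$ be its thickness,
and let $\xi_j$ be the one of its two bounding functions that is closer to $\xi_k$.
Then $|\xi_j-\xi_k|\le Cc$ on $B(y,c_0)$, so all derivatives of $\xi_j$ are
uniformly bounded. With the appropriate sign, the map
\begin{equation*}
  \Theta(y',w):=\big(y',\ \xi_j(y')\pm w\,h(y')/h(y)\big)
\end{equation*}
takes the flat slab $B(y,c_0)\times(0,h(y))$ onto the band. For $|w|<1$, all
derivatives of $\Theta$ and of its inverse are uniformly bounded. Let
$Q_r:=B(y,r)\times(0,\min\{r,h(y)\})$. Choose first $r$ and then $c$ so small that
$\Theta(Q_{2r})\subset B(x,1/2)$ and that $\Theta(Q_r)$ contains the part of the
band lying in $B(x,c)$.

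For $v=u\circ\Theta$ and the transformed operator $\tilde P$, Nirenberg's method
\cite{Nir} gives
\begin{equation*}
  \|v\|_{H^{m+1}(Q_r)}\le C\big(\|\tilde Pv\|_{H^{m-1}(Q_{2r})}
  +\|v\|_{L^2(Q_{2r})}\big),
\end{equation*}
and the constant does not depend on the thickness $h(y)$. Indeed, take cut-off
functions supported in the fixed box $B(y,2r)\times(-2r,2r)$. Their products with
the difference quotients of $v$ in the variables $y'$ belong to $H^1_0(Q_{2r})$.
After extension by zero, G\aa rding's inequality on the fixed box applies to them.
This bounds $\pa_{y'}^\alpha v$ in $H^1$, by induction on $|\alpha|\le m$. The
remaining derivatives are obtained by solving the equation for $\pa_w^2v$ and
differentiating. Neither step involves the thickness. Summing over the bands
proves \eqref{eq.local}.

On a polyhedral domain, $\Omega\cap B(x,c_0)$ is a half-ball for a fixed small
$c_0$, by \eqref{eq.second} below. There \eqref{eq.local} is the classical
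estimate.

Points $x'\in\Omega$ with $\dist(x',\pa\Omega)\ge c\vartheta(x')/4$ are handled by
interior regularity. So, for some $c'>0$ and every $x'\in\Omega$, the rescaled
estimate holds with the balls $B(x',c'\vartheta(x'))$ and
$B(x',\frac34\vartheta(x'))$. Since $\vartheta$ is $1$-Lipschitz, we can cover
$\Omega$ by countably many of the smaller balls so that the larger ones have
bounded overlap. Undoing the scaling, multiplying by $\vartheta(x')^{-a-1}$, and
summing the squares gives \eqref{eq.AIN}.
\end{proof}

\subsection{Analytic estimates}
Let $s\mapsto w_s$ be a $C^m$ map from a neighborhood of $0\in\RR^k$ to a Banach
space $E$. We write
\begin{equation*}
  [w]_{m,E}:=\sum_{|\alpha|\le m}\frac{\ep^{|\alpha|}}{\alpha!}
  \big\|\pa_s^\alpha w_s|_{s=0}\big\|_E.
\end{equation*}
By Leibniz's rule, this quantity is submultiplicative. If $w$ is analytic, it is
bounded independently of $m$ for small $\ep$.

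\begin{lemma}\label{lem.abstract}
Let $V$, $H$, and $E$ be Hilbert spaces, with $V\subset H$ continuously. Let
$P_s:V\to E$ and $Y_i(s):V\to H$ be bounded operators that are analytic in $s$
near $0\in\RR^k$. Assume that $\|v\|_V\le C(\|P_0v\|_E+\|v\|_H)$ for all $v\in V$.
Let $u_s\in V$ be $C^1$ as an $H$-valued function, with
$\pa_{s_i}u_s=Y_i(s)u_s$, and let $f_s:=P_su_s$ be $C^m$ with values in $E$. Then
$u_s$ is $C^m$ near $0$ with values in $V$, and
\begin{equation*}
  [u]_{m,V}\le C\big([f]_{m,E}+\|u_0\|_H\big),\qquad 0<\ep\le\ep_0,
\end{equation*}
with $C$ and $\ep_0$ independent of $u$ and $m$. If $P_s$ is only $C^\infty$ in
$s$, the same is true with constants depending on $m$.
\end{lemma}

\begin{proof}
Let $T_sv:=(P_sv,v)\in E\oplus H$. The operator $T_0$ is bounded below, so it has a
bounded left inverse $\Lambda$. Then $\Lambda_s:=(\Lambda T_s)^{-1}\Lambda$ is an
analytic left inverse of $T_s$ near $0$, and $u_s=\Lambda_s(f_s,u_s)$. If $u_s$ is
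$C^j$ in $H$, with $j\le m$, this formula shows that it is $C^j$ in $V$. The
equation $\pa_{s_i}u_s=Y_i(s)u_s$ then shows that it is $C^{j+1}$ in $H$. Hence
$u_s$ is $C^m$ in $V$. The same two identities give
\begin{gather*}
  [u]_{m,V}\le C\big([f]_{m,E}+[u]_{m,H}\big),\\
  [u]_{m,H}\le\|u_0\|_H+\ep\sum_i[Y_iu]_{m-1,H}\le\|u_0\|_H+C\ep\,[u]_{m,V}.
\end{gather*}
For small $\ep$ the last term can be absorbed. In the $C^\infty$ case, only the
bound on $[\Lambda_s]_m$ depends on $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $\maA$ consist of $\Omega$, $\Gamma$, and the sets given by Theorem
\ref{thm.stable} for the real and imaginary parts of the entries of $A$. Let
$\Phi$ be given by Theorem \ref{thm.action}. Then (i) holds. Composition with
$\Phi_s$ is an automorphism of $V$, because $\Phi_s$ is bi-Lipschitz and preserves
$\Omega$ and $\Gamma$.

Let $E=V^*$ be the antidual of $V$, and let $H=L^2(\Omega)$. Define $P_s:V\to V^*$
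by $\langle P_sv,w\rangle:=\maB(v\circ\Phi_{-s},w\circ\Phi_{-s})$. With
$M_s:=(D\Phi_s)^{-T}$, a change of variables gives
\begin{equation*}
  \langle P_sv,w\rangle=\int_\Omega(A\circ\Phi_s)\,(v,M_s\nabla v)\cdot
  (\overline w,M_s\nabla\overline w)\,\det D\Phi_s\,dx.
\end{equation*}
By stability, $A(\Phi_sx)$ has a uniformly bounded holomorphic extension for almost
every $x$. By Cauchy's estimates, $A\circ\Phi_s$ is thus analytic in $s$ with
values in $L^\infty$. So are $M_s$ and $\det D\Phi_s$. Hence $P_s$ is analytic. The
a priori inequality of Lemma \ref{lem.abstract} follows from \eqref{eq.Garding}.

Let $u_s:=u\circ\Phi_s$. The operators $X_i:V\to L^2$ are bounded, and
$\pa_{s_i}u_s=X_iu_s$ by Lemma \ref{lem.transl}. Also, $P_su_s$ is the function
$f_s:=(f\circ\Phi_s)\det D\Phi_s$, which is $C^{m-1}$ with values in $L^2$. For
$w\in V$ we have
\begin{equation*}
  \pa_{s_i}\langle f_s,w\rangle
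  =\pa_{s_i}\int_\Omega f\cdot\overline{w\circ\Phi_{-s}}\,dx
  =-\langle f_s,X_iw\rangle.
\end{equation*}
Thus $\pa_{s_i}f_s=-X_i^*f_s$, with $X_i^*:L^2\to V^*$ bounded. It follows that
$f_s$ is $C^m$ with values in $V^*$ and that
\begin{equation*}
  [f_s]_{m,V^*}\le C[f_s]_{m-1,L^2}\le C[f\circ\Phi_s]_{m-1,L^2}.
\end{equation*}
Lemma \ref{lem.abstract} now gives (ii), since
$\pa_s^\alpha u_s|_{s=0}=X^\alpha u$.

If a function is analytic (or smooth) near $\overline\Omega$, then its composition
with any motion is analytic (or smooth) in $s$ near $0$, with values in
$L^\infty(\Omega)$. Applied to $f$, this bounds the right side of \eqref{eq.main}
independently of $m$ for small $\ep$, and proves (iii). Applied to $A$, it shows
that $\maA=\{\Omega,\Gamma\}$ suffices, and proves the last assertions.
\end{proof}

By Theorem \ref{thm.stable}, statement (iii) also holds for any definable
$f\in L^2(\Omega)$, provided that the action is adapted to $f$ as well.

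\subsection{Two inequalities}
The remaining sections use two standard estimates. Let $u\in H^1_0(\Omega)$ solve
\eqref{eq.BVP} with $f\in L^2$, and let $w\ge0$ be bounded and Lipschitz. Expanding
the derivatives shows that
\begin{equation*}
  |\maB(wu,wu)-\maB(u,w^2u)|\le
  C\|u\nabla w\|_{L^2}\big(\|wu\|_{H^1}+\|u\nabla w\|_{L^2}\big).
\end{equation*}
By \eqref{eq.Garding}, we obtain, with $C$ independent of $w$,
\begin{equation}\label{eq.Agmon}
  \|wu\|_{H^1}^2\le C\Big(\int_\Omega w^2|f||u|\,dx+\|wu\|_{L^2}^2
  +\|u\nabla w\|_{L^2}^2\Big).
\end{equation}

Next, let $\delta:=\dist(\cdot,\pa\Omega)$ and $\Omega_1\subset\Omega$. Assume that,
for $x\in\Omega_1$, the set $\pa\Omega\cap B(x,C\delta(x))$ contains a Lipschitz
graph over an $(n-1)$-ball of radius $c\delta(x)$, with uniform constants. For
$v\in C_c^\infty(\Omega)$, the Poincar\'e inequality then bounds $|v|/\delta$ on
$\Omega_1$ by a multiple of the maximal function of $|\nabla v|$, as in \cite{Haj}.
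Hence
\begin{equation}\label{eq.Hardy}
  \|v/\delta\|_{L^2(\Omega_1)}\le C\|\nabla v\|_{L^2(\Omega)},
  \qquad v\in H^1_0(\Omega).
\end{equation}

We fix a smooth function $\psi:[0,\infty)\to[0,1]$ that equals $0$ on $[0,1]$ and
$1$ on $[2,\infty)$.

\section{Polyhedral domains in arbitrary dimensions}\label{sec.PD}

A \emph{polyhedral domain} is a bounded open set $\PP\subset\RR^n$ with
$\pa\PP=\pa\overline\PP$, together with a finite partition of $\pa\PP$ into
\emph{faces}. Each face $F$ is connected and open in its affine hull, $\overline F$
is a finite union of convex polytopes, and $\overline F\smallsetminus F$ is a union
of faces. The faces of dimension $n-1$ are the \emph{facets}. Their closures cover
$\pa\PP$. We let $\Sigma$ be the union of the other faces. Note that
\begin{equation}\label{eq.compare}
  |v|/\vartheta_0\le|v|_g\le C|v|/\vartheta.
\end{equation}

By Hoffman's bound \cite{Hof}, if $K$ and $K'$ are finite unions of convex
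polytopes, then on bounded sets
$\min\{1,\dist(\cdot,K\cap K')\}\le C(\dist(\cdot,K)+\dist(\cdot,K'))$. For distinct
faces $F$ and $F'$, it follows that
\begin{equation}\label{eq.second}
  \vartheta\le C(d_F+d_{F'}).
\end{equation}
It also follows that, for each $x$, a facet $F$ has a face $F'$ in its boundary with
$d_{F'}\le C(d_F+\vartheta)$. Since $T_{F'}\subset T_F$, we obtain for \emph{every}
face
\begin{equation}\label{eq.allfaces}
  \dist(v,T_F)\le C(d_F+\vartheta)\,|v|_g.
\end{equation}

\subsection{An explicit motion}
Let $T$ range over the non-zero spaces that are intersections of one or more of the
$T_F$. Let $\delta_T$ be the distance to the union of the faces $F$ with
$T\not\subset T_F$, so that $\delta_T\le\vartheta_0$. Let $\tilde\delta_T$ and
$\tilde\vartheta$ be the regularized distances \cite[Chapter VI]{Stein}. For a large
constant $K$, put
\begin{equation*}
  \chi_T:=\tilde\delta_T\,\psi(K\tilde\delta_T/\tilde\vartheta).
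\end{equation*}
This function is smooth outside $\Sigma$, extends to a Lipschitz function on
$\RR^n$, and satisfies $|\nabla^2\chi_T|\le C/\vartheta$. For
$s=(s_T)\in\bigoplus T$, we define
\begin{equation*}
  \Psi_s(x):=x+L(x)s,\qquad L(x)s:=\sum_T\chi_T(x)s_T.
\end{equation*}
For $x\in\PP$, let $T(x)$ be the space parallel to a facet nearest to $x$.

\begin{lemma}\label{lem.poly}
For small real $s$, the map $\Psi_s$ preserves $\PP$ and each of its faces. We have
$|L(x)s|_g\le C|s|$. Conversely, every $v\in T(x)$ is of the form $L(x)s$ with
$|s|\le C|v|_g$.
\end{lemma}

\begin{proof}
For $x\in F$ we have $L(x)s\in T_F$. By induction on the dimension, assume that
$\overline F\smallsetminus F$ is preserved. The path $t\mapsto\Psi_{ts}(x)$ lies in
the affine hull of $F$ and, by injectivity, avoids $\overline F\smallsetminus F$.
Hence $\Psi_s(F)\subset F$. The image is open and closed in $F$, so it equals $F$.
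The same path argument shows that $\PP$ and its exterior are preserved. The bound on
$|L(x)s|_g$ holds because $\chi_T\le Cd_F$ whenever $T\not\subset T_F$.

Fix $x$ and list all faces as $F_1,F_2,\dots$, with distances $d_1\le d_2\le\dots$
from $x$, where $F_1$ is the chosen nearest facet. By \eqref{eq.second},
$d_2\ge c\vartheta(x)$. Let $T_j:=T_{F_1}\cap\dots\cap T_{F_j}$. This sequence
decreases from $T(x)$ to $0$. Write $v=\sum v_j$, with $v_j\in T_j$ orthogonal to
$T_{j+1}$. By \eqref{eq.allfaces},
\begin{equation*}
  |v_j|\le\dist(v,T_{j+1})\le C\sum_{i\le j+1}\dist(v,T_{F_i})\le Cd_{j+1}|v|_g.
\end{equation*}
If $T_j\ne0$, then $\delta_{T_j}(x)\ge d_{j+1}\ge c\vartheta(x)$. For $K$ large, we
therefore have $\chi_{T_j}(x)\ge cd_{j+1}$. Hence $v_j/\chi_{T_j}(x)\in T_j$ has
length at most $C|v|_g$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm.poly}}
The case $m=0$ of (ii) is (i). Conversely, assume (i). Let $u\in V_a$ and $f=Pu$, and
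assume that $\|f\|_{m,a-1,\ep}$ is finite. By interior regularity,
$u\in H^{m+2}_{\rm loc}(\PP)$. All constants below are independent of $m$. It suffices
to prove \eqref{eq.poly} with $C\ep$ in place of $\ep$ on the right side.

\emph{Step 1: tangential derivatives.} We apply Lemma \ref{lem.abstract} to
$u_s=u\circ\Psi_s$, with $V=V_a$, $E=\Kond{0}{a-1}$, and $H=\vartheta_0\Kond{0}{a}$.
Since $\Psi_s$ is bi-Lipschitz and preserves the faces, the values of $\vartheta$,
$\vartheta_0$, and $g$ at $x$ and at $\Psi_sx$ are comparable. The bound
$|D^2\Psi_s|\le C/\vartheta$ then shows that $u_s\in V_a$.

Let $R(s):=(D\Psi_s)^{-T}\nabla$, so that $(\nabla^ju)\circ\Psi_s=R(s)^ju_s$. The
matrix $(D\Psi_s)^{-T}$ is analytic in $s$ in the Banach algebra with norm
$\|M\|_\infty+\|\vartheta\nabla M\|_\infty$. Hence
$R(s)^j:V_a\to\Kond{0}{a+1-j}$ is analytic for $j\le2$. If
$P=\sum_{j\le2}A_j\nabla^j$, then $P_s:=\sum(A_j\circ\Psi_s)R(s)^j$ is analytic and
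$P_su_s=f\circ\Psi_s$. Let $L_i$ be the columns of $L$. Then
$\pa_{s_i}u_s=L_i\cdot R(s)u_s$, and $Y_i(s):=L_i\cdot R(s)$ is analytic from $V_a$
to $H$, because $|L_i|\le C\vartheta_0$.

Since $\Psi_s$ is affine in $s$, for $w\in H^m_{\rm loc}(\PP)$ and $|\alpha|\le m$
we have, in $L^2_{\rm loc}$,
\begin{equation}\label{eq.chain}
  \pa_s^\alpha(w\circ\Psi_s)=\big((D^{|\alpha|}w)\circ\Psi_s\big)[L^\alpha],
\end{equation}
where $L^\alpha$ contains $L_i$ with multiplicity $\alpha_i$. By Lemma
\ref{lem.poly}, the map $U\mapsto(U\circ\Psi_s)[L^\alpha]$ is bounded, uniformly in
$s$, from tensor fields with norm $\|\vartheta^{1-a}|U|_g\|_{L^2}$ to $E$. It is
strongly continuous in $s$, by the density of continuous fields with compact support.
Thus $f\circ\Psi_s$ is $C^m$ in $E$, and
$[f\circ\Psi_s]_{m,E}\le\|f\|_{m,a-1,C\ep}$. In the same way, $u_s$ is $C^1$ in $H$.

Lemma \ref{lem.abstract} now bounds $[u]_{m,V_a}$, and hence also
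$[(\nabla^ju)\circ\Psi_s]_m$ in $\Kond{0}{a+1-j}$. Let $|D^kw|_{\rm tan}$ be the
$g$-norm of the restriction of $D^kw(x)$ to $T(x)$. The last part of Lemma
\ref{lem.poly} gives
$|D^kw|_{\rm tan}/k!\le C^k\sum_{|\alpha|=k}|D^kw[L^\alpha]|/\alpha!$. Using
\eqref{eq.chain} at $s=0$, we conclude that, for small $\ep$,
\begin{equation}\label{eq.tan}
  \sum_{j\le2}\sum_{k\le m}\frac{\ep^k}{k!}
  \big\|\vartheta^{j-a-1}|D^k\nabla^ju|_{\rm tan}\big\|_{L^2}
  \le C\big(\|f\|_{m,a-1,C\ep}+\|u\|_H\big).
\end{equation}

\emph{Step 2: the normal direction.} This step is pointwise. Fix a point $x$ at which
the equation and its derivatives up to order $m$ hold, and regard $t:=\vartheta(x)$
as a constant. Use coordinates given by an orthonormal basis $e_1,\dots,e_n$ such
that $e_1,\dots,e_{n-1}$ span $T(x)$ and are also $g$-orthogonal. Put
$\rho_i:=\ep/|e_i|_g$ for $i<n$ and $\rho_n:=\mu\ep t$, with $0<\mu\le1$ to be
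chosen. By \eqref{eq.compare}, all $\rho_i$ are at most $C\ep$, and
$\rho_n\le C\mu\min\{t,\rho_1,\dots,\rho_{n-1}\}$. Let
\begin{equation*}
  N(w):=\sum_{|\alpha|\le m}\frac{\rho^\alpha}{|\alpha|!}|\pa^\alpha w(x)|,
\end{equation*}
and let $N_0(w)$ be the part of the sum with $\alpha_n=0$. Since
$\binom\alpha\beta\le\binom{|\alpha|}{|\beta|}$, we have $N(ww')\le N(w)N(w')$.

Let $W:=(t^{-2}u,t^{-1}\nabla u,\nabla^2u)$, and let $W'$ be $W$ without the
component $\pa_n^2u$. By strong ellipticity, $\pa_n^2u=M_1W'+M_2f$, where $M_1$ and
$M_2$ satisfy analytic bounds at $x$ that are uniform in $x$ and in the basis. For
small $\ep$, this gives
\begin{equation*}
  N(W)\le C\big(N(W')+N(f)\big),
\end{equation*}
with $C$ independent of $\mu$. Each component of $\pa_nW'$ is obtained from a
component of $W$ either by multiplying by $t^{-1}$ or by applying some $\pa_i$ with
$i<n$. Hence
\begin{equation*}
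  N(W')\le N_0(W)+C\mu N(W).
\end{equation*}
We fix $\mu$ small and obtain $N(W)\le C(N_0(W)+N(f))$.

If $|v|_g\le1$, then $|v_n|\le Ct$, by \eqref{eq.allfaces} for the nearest facet. By
\eqref{eq.compare}, $|v-v_ne_n|_g\le C$. Therefore $|v_i|\le C\rho_i/\ep$ for all
$i$. In the other direction, $|\rho_ie_i|_g\le C\ep$ for all $i$. So, for each
$l\le m$,
\begin{equation*}
  \frac{(2c\ep)^l}{l!}|D^lW|_g\le N(W)\le
  C\sum_{k\le m}\frac{(C\ep)^k}{k!}\big(|D^kW|_{\rm tan}+|D^kf|_g\big).
\end{equation*}
We multiply by $2^{-l}\vartheta^{1-a}$, take $L^2$ norms, and sum over $l$. Together
with \eqref{eq.tan}, this proves (ii).

\emph{Step 3: small weights.} The argument here is standard, compare \cite{BMNZ}.
Using the cut-off functions $\psi(\tilde\vartheta/t)$, $t\to0$, it suffices to prove
(i) for $u$ vanishing near $\Sigma$. We may then take $w=\vartheta^{-a}$ in
\eqref{eq.Agmon}. Inequality \eqref{eq.Hardy} holds with $\Omega_1=\PP$, and
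$\delta\le\vartheta$. Thus $\|u\nabla w\|_{L^2}\le C|a|\,\|wu\|_{H^1}$ and
$\int w^2|f||u|\le C\|f\|_{\Kond{0}{a-1}}\|wu\|_{H^1}$. For small $|a|$ we get
\begin{equation*}
  \|u\|_{\Kond{0}{a+1}}\le C\|wu\|_{H^1}\le
  C\big(\|f\|_{\Kond{0}{a-1}}+\|u\|_{\Kond{0}{a}}\big).
\end{equation*}
Theorem \ref{thm.iso} with $m=1$ gives (i). \qed

\begin{remark}\label{rem.sharp}
Unlike \eqref{eq.AIN}, estimate \eqref{eq.poly} does not hold for all $a$. Take
$\PP=(0,\pi)^3$, $P=-\Delta$, and $a<-2$. In cylindrical coordinates around the
$z$-axis, let $u_k=(1-\psi(2r))K_2(kr)\sin2\theta\,\sin kz$, where $K_2$ is the
modified Bessel function. Then $u_k\in V_a$, and $\Delta u_k$ decays exponentially in
$k$, with all its derivatives. We have $\|u_k\|_{\Kond{0}{a+1}}\le Ck^a$, whereas the
derivative along the edge gives
$\|\vartheta^{-a-1}|Du_k|_g\|_{L^2}\ge ck^{a+1}$. So \eqref{eq.poly} fails for $m=1$,
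even if its last term is replaced by the larger norm $\|u\|_{\Kond{0}{a+1}}$.
\end{remark}

\section{An approximation result}\label{sec.AP}

Let $\Omega$ be bounded, open, and subanalytic. The points at which
$\RR^n\smallsetminus\Omega$ has local dimension at most $n-2$ form a set of zero
capacity. We add them to $\Omega$, which changes neither $H^1_0(\Omega)$ nor Problem
\eqref{eq.BVP}. Then $\pa\Omega$ has dimension $n-1$ at each of its points. As before,
$\delta$ is the distance to $\pa\Omega$.

\begin{lemma}\label{lem.Hardy}
There are a closed definable set $\Sigma'\subset\pa\Omega$, possibly empty, and
$\nu\ge1$ such that $\varrho:=\min\{1,\dist(\cdot,\Sigma')\}$ satisfies, for all
$v\in H^1_0(\Omega)$,
\begin{equation*}
  \|v/\varrho\|_{L^2}\le C\|v\|_{H^1},\qquad
  \|v/\delta\|_{L^2}\le C\big(\|v\|_{H^1}+\|v/\varrho^\nu\|_{L^2}\big).
\end{equation*}
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm.Val} to $\pa\Omega$, and let $D_k$ be the interior of
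$G_k^{-1}(\pa\Omega)$. Then $\pa\Omega=\bigcup G_k(\overline D_k)$. Let $Z_k$ be the
set of points at which $\pa D_k$ is not a $C^1$ hypersurface of $\RR^{n-1}$, and let
$\Sigma':=\bigcup G_k(Z_k)$. This set has dimension at most $n-3$, and it is empty if
$n=2$. By three applications of Theorem \ref{thm.Val}, it is covered by finitely many
images of $\RR^{n-3}$ under bi-Lipschitz homeomorphisms of $\RR^n$. The first
inequality thus follows from Hardy's inequality in $\RR^3$.

For $y\in\overline D_k$, let $r(y)$ be the supremum of the $r\in[0,1]$ such that
$D_k\cap B(y,r')$ contains a ball of radius $r'/4$ for all $0<r'\le r$. This function
is definable, and it is bounded away from zero on compact subsets of
$\overline D_k\smallsetminus Z_k$. By the \L ojasiewicz inequality,
$r(y)\ge c\varrho(G_k(y))^\nu$. Applying this at a boundary point nearest to $x$, we
see that \eqref{eq.Hardy} holds with $\Omega_1=\{\delta\le c'\varrho^\nu\}$, for small
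$c'$. Outside $\Omega_1$ we have $1/\delta\le C/\varrho^\nu$.
\end{proof}

Take an action as in Theorem \ref{thm.action} that preserves $\Omega$, and choose
coordinates $\tau$ on each open orbit in $\Omega$. Divide $[-p,p]^n$ into unit cubes.
In the variables $e^{\tau_i}$ this is a geometric mesh. Let $R_p$ be the space of
functions that are polynomials of degree at most $p$ in each $\tau_i$ on each of these
cubes, in each orbit, and that vanish elsewhere. Let $\omega_t$ be a standard
mollifier of radius $t$. For $0<\kappa\le1$, we put
\begin{equation*}
  h:=e^{-\kappa p},\qquad \chi:=\psi(\delta/h)\,\psi(\varrho/h^\kappa),\qquad
  S_p:=\{\chi\,(\omega_{h^3}*v)|_\Omega,\ v\in R_p\}.
\end{equation*}
Then $S_p\subset H^1_0(\Omega)$ and $N:=\dim S_p\le Cp^{2n}$.

\begin{theorem}
Let $u\in H^1_0(\Omega)$ solve \eqref{eq.BVP}, where $f$ and the coefficients of $P$
are analytic near $\overline\Omega$. For every sufficiently small $\kappa$ there are
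$b,C>0$ such that, for all $p\ge1$,
\begin{equation*}
  \inf_{v\in S_p}\|u-v\|_{H^1(\Omega)}\le C\exp\big(-bN^{1/(2n)}\big).
\end{equation*}
If $\maB$ is coercive, the Galerkin solutions in $S_p$ converge at this rate.
\end{theorem}

\begin{proof}
We extend $u$ by zero. It suffices to bound the error by $Ce^{-bp}$ for large $p$. The
last statement then follows from C\'ea's lemma.

\emph{Step 1: approximation in $L^2$.} Let $O=\phi(\RR^n)$ be an open orbit, and let
$K$ be as in Theorem \ref{thm.main}(iii). For a unit lattice cube $Q$, put
\begin{equation*}
  M_Q:=\sum_\alpha\frac{(2K)^{-|\alpha|}}{\alpha!}\|X^\alpha u\|_{L^2(\phi(Q))}.
\end{equation*}
By Minkowski's inequality, $\sum M_Q^2<\infty$. By \eqref{eq.Jac} and Sobolev's
embedding, $u\circ\phi$ extends holomorphically to a complex neighborhood of $Q$ of
fixed size, where it is bounded by $CM_Q\operatorname{vol}(\phi(Q))^{-1/2}$. By
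Bernstein's theorem, polynomials of degree $p$ in each variable approximate it in
$L^2(\phi(Q))$ with error at most $CM_Qe^{-cp}$.

The function $e^{-|\tau|}$, with $|\tau|=\max|\tau_i|$, is definable, continuous, and
positive on $O$. By the \L ojasiewicz inequality, the set $\{|\tau|>p\}$ lies within
distance $Ce^{-cp}$ of $\pa O$. By \eqref{eq.tube}, its volume is at most $Ce^{-cp}$.
Since $u\in L^q$ for some $q>2$, we obtain $u_p\in R_p$ with
$\|u-u_p\|_{L^2}\le Ce^{-c_1p}$, for some $c_1>0$.

\emph{Step 2: decay at the boundary.} By \eqref{eq.tube} and H\"older's inequality,
$\delta^{-\gamma}u$ and $\delta^{-\gamma}f$ are in $L^2(\Omega)$ for small $\gamma>0$.
Note also that $\delta\le C\varrho$. We use \eqref{eq.Agmon} with the two weights
$w_1=(\varrho+t)^{-\gamma}$ and $w_2=\varrho^\nu(\delta+t)^{-\gamma}$, $t>0$. They
satisfy
\begin{equation*}
  |\nabla w_1|\le\gamma w_1/\varrho,\qquad
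  |\nabla w_2|\le\gamma w_2/\delta+\nu\delta^{-\gamma}.
\end{equation*}
In both cases, Lemma \ref{lem.Hardy} gives
$\|u\nabla w_i\|_{L^2}\le C\gamma\|w_iu\|_{H^1}+C\|\delta^{-\gamma}u\|_{L^2}$. For small
$\gamma$, the norms $\|w_iu\|_{H^1}$ are therefore bounded independently of $t$. Using
Lemma \ref{lem.Hardy} again and letting $t\to0$, we obtain
\begin{equation*}
  \varrho^{-\gamma}\big(|\nabla u|+|u|/\varrho\big)\in L^2,\qquad
  \varrho^\nu\delta^{-\gamma}\big(|\nabla u|+|u|/\delta\big)\in L^2.
\end{equation*}
Write $1-\chi=(1-\psi(\varrho/h^\kappa))+\psi(\varrho/h^\kappa)(1-\psi(\delta/h))$. The
first term is supported where $\varrho\le2h^\kappa$. The second is supported where
$\varrho\ge h^\kappa$ and $\delta\le2h$. Hence
\begin{equation*}
  \|u-\chi u\|_{H^1}\le C\big(h^{\kappa\gamma}+h^{\gamma-\nu\kappa}\big).
\end{equation*}

\emph{Step 3: smoothing.} We have $|\nabla\chi|\le C/h$, and interior regularity gives
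$\|\nabla^2u\|_{L^2(\{\delta>h/2\})}\le C/h$. Therefore
\begin{equation*}
  \|\chi(u-\omega_{h^3}*u)\|_{H^1}\le Ch^2,\qquad
  \|\chi\,\omega_{h^3}*(u-u_p)\|_{H^1}\le Ch^{-3}e^{-c_1p}.
\end{equation*}
If $\nu\kappa<\gamma$ and $3\kappa<c_1$, all these errors decay exponentially in $p$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGN} B. Ammann, N. Gro\ss e, and V. Nistor, \emph{Analysis and boundary value
problems on singular domains: an approach via bounded geometry}, C. R. Math. Acad. Sci.
Paris 357 (2019).

\bibitem{AIN} B. Ammann, A. D. Ionescu, and V. Nistor, \emph{Sobolev spaces on Lie
manifolds and regularity for polyhedral domains}, Doc. Math. 11 (2006).

\bibitem{Ang} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc.
Edinburgh Sect. A 115 (1990).

\bibitem{BG} I. Babu\v ska and B. Q. Guo, \emph{Regularity of the solution of elliptic
problems with piecewise analytic data. Part I}, SIAM J. Math. Anal. 19 (1988).

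\bibitem{BMN} C. B\u acu\c t\u a, A. L. Mazzucato, and V. Nistor, \emph{Anisotropic
regularity and optimal rates of convergence for the Finite Element Method on three
dimensional polyhedral domains}, arXiv:1205.2128.

\bibitem{BMNZ} C. B\u acu\c t\u a, A. L. Mazzucato, V. Nistor, and L. Zikatanov,
\emph{Interface and mixed boundary value problems on $n$-dimensional polyhedral
domains}, Doc. Math. 15 (2010).

\bibitem{BN} G. Binyamini and D. Novikov, \emph{Complex cellular structures}, Ann. of
Math. 190 (2019).

\bibitem{BCD} A. Buffa, M. Costabel, and M. Dauge, \emph{Anisotropic regularity results
for Laplace and Maxwell operators in a polyhedron}, C. R. Math. Acad. Sci. Paris 336
(2003).

\bibitem{CDN} M. Costabel, M. Dauge, and S. Nicaise, \emph{Analytic regularity for
linear elliptic systems in polygons and polyhedra}, Math. Models Methods Appl. Sci. 22
(2012); arXiv:1002.1772.

\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge
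University Press, 1998.

\bibitem{EPS} J. Escher, J. Pr\"uss, and G. Simonett, \emph{A new approach to the
regularity of solutions for parabolic equations}, in: Evolution equations, Dekker, 2003.

\bibitem{FMMS} M. Faustmann, C. Marcati, J. M. Melenk, and Ch. Schwab, \emph{Weighted
analytic regularity for the integral fractional Laplacian in polyhedra},
arXiv:2307.11679.

\bibitem{Haj} P. Haj\l asz, \emph{Pointwise Hardy inequalities}, Proc. Amer. Math. Soc.
127 (1999).

\bibitem{Hof} A. J. Hoffman, \emph{On approximate solutions of systems of linear
inequalities}, J. Research Nat. Bur. Standards 49 (1952).

\bibitem{LR} J.-M. Lion and J.-P. Rolin, \emph{Th\'eor\`eme de pr\'eparation pour les
fonctions logarithmico-exponentielles}, Ann. Inst. Fourier 47 (1997).

\bibitem{Mos} T. Mostowski, \emph{Lipschitz equisingularity}, Dissertationes Math. 243
(1985).

\bibitem{Nir} L. Nirenberg, \emph{Remarks on strongly elliptic partial differential
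equations}, Comm. Pure Appl. Math. 8 (1955).

\bibitem{Par} A. Parusi\'nski, \emph{Lipschitz stratification of subanalytic sets}, Ann.
Sci. \'Ecole Norm. Sup. 27 (1994).

\bibitem{SS} D. Sch\"otzau and Ch. Schwab, \emph{Exponential convergence of $hp$-FEM for
elliptic problems in polyhedra: mixed boundary conditions and anisotropic polynomial
degrees}, Found. Comput. Math. 18 (2018).

\bibitem{Stein} E. M. Stein, \emph{Singular integrals and differentiability properties
of functions}, Princeton University Press, 1970.

\bibitem{V1} G. Valette, \emph{Lipschitz triangulations}, Illinois J. Math. 49 (2005).

\bibitem{V2} G. Valette, \emph{Regular vectors and bi-Lipschitz trivial stratifications
in o-minimal structures}, arXiv:2110.05759.

\bibitem{V3} G. Valette, \emph{On subanalytic geometry}, arXiv:2507.23622.

\bibitem{V4} G. Valette, \emph{$W^{1,p}$ priori estimates for solutions of linear
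elliptic PDEs on subanalytic domains}, arXiv:2506.22913.

\end{thebibliography}

\end{document}
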